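\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Ff}{\mathscr{F}}
\newcommand{\Ll}{\mathscr{L}}
\newcommand{\Jj}{\mathscr{J}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
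\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
By a theorem of Tamagawa, a smooth surjection onto an affine curve over a finite field, with geometrically irreducible generic fiber, acquires a section on a finite \'etale cover of the curve. We solve the corresponding problem for smooth projective morphisms over affine bases of any dimension, both in characteristic $p$ and over $p$-adic rings such as affinoid algebras. More generally, a smooth scheme over such a base has a point on a finite \'etale cover as soon as it has one on a finite syntomic cover. In particular, every vector bundle becomes a sum of line bundles on a finite \'etale cover. The proof combines a Noether normalization along a finite subscheme with a perturbation by $p$-th powers.
\end{abstract}

\title{Finite \'etale quasi-sections and splitting theorems}
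\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{s:intro}

\subsection{}
This paper is about solving smooth systems of equations on finite \'etale covers of an affine scheme. We show that in characteristic $p$, and over $p$-adic rings, a solution on a finite syntomic cover can always be traded for a solution on a finite \'etale cover (Theorem~\ref{main}, see \ref{intro:main} below). It follows that smooth projective families acquire sections on finite \'etale covers (Theorem~\ref{projective}), and that the splitting principle for vector bundles holds in the finite \'etale topology (Corollary~\ref{splitting}). Readers who know the work of Tamagawa and of Gabber--Liu--Lorenzini may go directly to \ref{setup}.

\subsection{}
Let $X\to S$ be a morphism. Following \cite{Tamagawa}, a \emph{quasi-section} is an $S$-morphism $T\to X$ such that $T\to S$ is surjective. It is called finite, finite \'etale, etc., if $T\to S$ is so. The existence of finite quasi-sections is known as \emph{Skolem's problem}. Rumely \cite{Rumely} and Moret-Bailly \cite{MoretBailly} solved it for $S$ the spectrum of a ring of integers or an affine curve over a finite field: there a separated surjection of finite type, with $X$ irreducible and the generic fiber geometrically irreducible, has a finite quasi-section.

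Over more general bases some hypothesis on $X$ is needed, as one sees from $\mathbb{G}_m$-torsors of infinite order over a normal base. The natural one is projectivity. Gabber, Liu and Lorenzini \cite[Theorem 6.3]{GLL} proved that a smooth projective surjection onto \emph{any} affine scheme has a quasi-section which is finite and syntomic (that is, finite, flat, finitely presented, with local complete intersection fibers). They deduced that every vector bundle on an affine scheme splits into line bundles on a finite syntomic cover.

\subsection{}
\label{intro:tamagawa}
The \emph{unramified Skolem problem} asks for a finite \'etale quasi-section of a smooth morphism. This is much more demanding, since the branch locus of a finite cover is expected to be a divisor. The methods of \cite{GLL} only keep that divisor away from a given finite set of points of $S$. Over $\CC$ nothing more can be hoped for, because an affine variety may well be simply connected.

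In characteristic $p$ the situation is different. Tamagawa \cite{Tamagawa} showed that if $S$ is a smooth affine curve over a finite field, then a smooth surjection $X\to S$ with geometrically irreducible generic fiber has a finite \'etale quasi-section. To the best of our knowledge the problem has remained open over bases of higher dimension, even for $\PP^1$-bundles.

\subsection{}
\label{intro:kpi1}
What is known in higher dimension concerns abelian invariants. Achinger \cite{AchingerWild} proved that every connected affine $\FF_p$-scheme is a $K(\pi,1)$: any class of positive degree in the cohomology of a locally constant constructible abelian sheaf dies on a finite \'etale cover. He proved the same for $\Spec A$ and $\Spec A[1/p]$ when $A$ is noetherian and henselian along $p$. His proof uses higher ramification theory and, in mixed characteristic, perfectoid spaces. It does not produce sections of nonlinear fibrations.

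\subsection{}
\label{setup}
Fix a prime $p$. We will work with rings $A$ satisfying the following condition:
\begin{equation}\tag{$*$}
\text{\emph{$A=A_0$ or $A=A_0[1/p]$, for a ring $A_0$ whose Jacobson radical contains $p$.}}
\end{equation}
This covers all $\FF_p$-algebras, all rings $A_0$ which are henselian along $p$ together with their localizations $A_0[1/p]$, and all affinoid algebras over complete non-archimedean fields of residue characteristic $p$. No noetherian hypothesis is made. For $S=\Spec A$, consider the statements:

\smallskip
{\bf (A)} \emph{a smooth $S$-scheme with a finite syntomic quasi-section has a finite \'etale one,}

{\bf (B)} \emph{every smooth projective surjection $X\to S$ has a finite \'etale quasi-section,}

{\bf (C)} \emph{every vector bundle on $S$ becomes a sum of line bundles on a finite \'etale cover.}

\smallskip
\noindent By \cite{GLL} we have (A)$\Rightarrow$(B), and flag bundles give (B)$\Rightarrow$(C). All three fail for smooth affine varieties over $\CC$ (see \ref{ex:charzero}).

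\subsection{}
\label{intro:main}
Our main result is the following.

\begin{theorem*}[\ref{main}+\ref{projective}+\ref{splitting}]
If $A$ satisfies $(*)$, then {\rm (A)}, {\rm (B)} and {\rm (C)} hold for $S=\Spec A$.
\end{theorem*}

Since \'etale morphisms are syntomic, the condition in (A) is also necessary. We prove (A) for smooth algebraic spaces and stacks as well, under mild hypotheses on the diagonal. In fact the argument applies to any property of $A$-algebras which lifts along henselian pairs. For this reason it also gives a short proof of the $K(\pi,1)$ theorem of \ref{intro:kpi1}, for all rings satisfying $(*)$, with no ramification theory (Corollary~\ref{kpi1}).

The proof has three steps. Let $Y\to X$ be a finite syntomic quasi-section. First, we replace $Y$ by a cover which embeds in some $\AA^c_S$ with trivial normal bundle. By smoothness, $Y\to X$ extends to an \'etale neighborhood $W$ of $Y$ in $\AA^c_S$. Second, we shrink $W$ around $Y$ so that it admits a \emph{finite} map $(f_1,\ldots,f_c)\colon W\to\AA^c_S$. Third, if $\sigma_1,\ldots,\sigma_c$ are suitably scaled \'etale coordinates on $W$ and $q$ is a large power of $p$, then the equations
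\[ f_1^q=\sigma_1,\quad\ldots,\quad f_c^q=\sigma_c \]
define a finite \'etale cover of $S$ inside $W$. Only the last step uses $(*)$.

\subsection{}
\label{intro:noether}
The second and third steps give a result of independent interest. Kedlaya \cite{Kedlaya} showed that a smooth variety in characteristic $p$ is locally a finite \'etale cover of affine space. Here is a version over an arbitrary affine base.

\begin{theorem*}[\ref{noether}+\ref{key}]
Let $W\to S$ be a finitely presented morphism of affine schemes, and let $Y\subseteq W$ be a closed subscheme which is defined by $c$ equations and is finite over $S$. Then some open neighborhood of $Y$ in $W$ admits a finite $S$-morphism to $\AA^c_S$. If moreover $S$ is an $\FF_p$-scheme, $Y\to S$ is surjective, and $W$ is \'etale over $\AA^c_S$, this morphism can be chosen finite \'etale.
\end{theorem*}

\subsection{}
Several of the ingredients have a history. Adding $p$-th powers to make a map finite without changing its differential is the device of \cite{Kedlaya} and \cite{AchingerWild}, and in dimension one it underlies the superseparable polynomials of \cite{Tamagawa}. That exponents divisible by a high power of $p$ serve the same purpose in mixed characteristic is an idea of Achinger \cite[\S 5]{Achinger}. Passing to an \'etale neighborhood in affine space goes back, in this context, to a remark of Gabber used in \cite{AchingerWild}. All of these arguments in higher dimension normalize over a field or a valuation ring. The new points here are the normalization over an arbitrary base (Proposition~\ref{noether}) and the reduction to trivial normal bundles (Proposition~\ref{framing}), which makes it applicable.

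\subsection{Outline}
Section~\ref{s:henselian} introduces the properties of algebras to which the method applies. Sections~\ref{s:framing} and~\ref{s:noether} contain the technical work, and the main theorems are deduced in Section~\ref{s:main}. Section~\ref{s:examples} shows by examples that the hypotheses cannot be dropped. Section~\ref{s:applications} gives the applications to bundles, torsors and cohomology.

\subsection{Conventions}
A \emph{cover} is a finite, locally free, surjective morphism, and the same word is used for the corresponding map of rings. A projective morphism to an affine scheme $S$ is one which factors through a closed immersion into some $\PP^N_S$.

\section{Henselian properties}
\label{s:henselian}

This section isolates the only consequence of smoothness that we will use.

\begin{definition}\label{def:henselian}
Let $A$ be a ring. A property $\Pp$ of $A$-algebras is \emph{henselian} if:
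\begin{enumerate}[(i)]
\item whenever $B$ has $\Pp$ and there is an $A$-algebra map $B\to B'$, also $B'$ has $\Pp$;
\item if a filtered colimit of $A$-algebras has $\Pp$, then so does one of its terms;
\item if $(B,I)$ is a henselian pair over $A$ and $B/I$ has $\Pp$, then $B$ has $\Pp$.
\end{enumerate}
\end{definition}

\subsection{Examples}
\label{ex:henselian}
Let $S=\Spec A$. In each of the following examples, (i) is clear and (ii) is a standard limit argument.

\begin{enumerate}[(a)]
\item Let $X$ be a smooth $S$-scheme, a smooth quasi-separated algebraic space over $S$, or a smooth algebraic stack over $S$ with quasi-affine diagonal. The property ``$X(B)$ is nonempty'' is henselian. Indeed, for a henselian pair $(B,I)$ every object of $X(B/I)$ lifts to $X(B)$, by \cite[Proposition 2.1.4, Example 2.1.5]{BouthierCesnavicius} and \cite[Proposition 6.1.1(a)]{Cesnavicius}.
\item Let $L$ be a line bundle on $S$ and $n\geq 1$. The property ``the class of $L$ is an $n$-th power in $\Pic(B)$'' is henselian, since $\Pic(B)\to\Pic(B/I)$ is bijective for a henselian pair \cite[Theorem 2.1.6]{BouthierCesnavicius}.
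\item Let $\Ff$ be a torsion abelian sheaf on the \'etale site of $S$, and let $\zeta\in H^i(S,\Ff)$. The property ``$\zeta$ vanishes on $\Spec B$'' is henselian. This is Gabber's theorem \cite{Gabber} that $H^i(\Spec B,\Ff)\to H^i(\Spec B/I,\Ff)$ is bijective for a henselian pair.
\end{enumerate}

\begin{lemma}\label{neighborhood}
Let $\Pp$ be henselian, let $Q$ be an $A$-algebra, and let $I\subseteq Q$ be an ideal such that $Q/I$ has $\Pp$. There is an \'etale $Q$-algebra $Q'$ with $Q/I\xrightarrow{\sim}Q'/IQ'$ which has $\Pp$.
\end{lemma}

\begin{proof}
The henselization of $Q$ along $I$ has $\Pp$ by (iii). It is a filtered colimit of \'etale $Q$-algebras $Q'$ with $Q'/IQ'=Q/I$, so we conclude by (ii).
\end{proof}

\subsection{}
\label{stable}
We will use repeatedly that if $p$ lies in the Jacobson radical of $A_0$, then it lies in the Jacobson radical of every integral $A_0$-algebra. In particular, in $(*)$ we may replace $A_0$ by its image in $A$. It also follows that a finite algebra over a ring satisfying $(*)$ again satisfies $(*)$. In the case $A=A_0[1/p]$, one multiplies a finite set of generators by a power of $p$ to make them integral over $A_0$.

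\section{Framed covers}
\label{s:framing}

In this section $S$ is an arbitrary affine scheme. We show that the normal bundle of a finite syntomic cover can be trivialized by passing to a further cover (Proposition~\ref{framing}).

\begin{definition}
A finite syntomic cover $Y\to S$ is \emph{framed} if, for some $c$, there is a closed immersion $Y\to\AA^c_S$ over $S$ whose conormal module is free (necessarily of rank $c$).
\end{definition}

The word is borrowed from the theory of framed correspondences, where the relation with the cotangent complex used below also appears \cite{EHKSY}.

\subsection{}
\label{tau}
Let $T\to S$ be a syntomic morphism of affine schemes. A closed immersion of $T$ into a smooth $S$-scheme $P$ is regular, so its conormal sheaf $\mathscr{C}$ is locally free of finite rank. Put
\[ \tau(T/S)=[\Omega^1_{P/S}|_T]-[\mathscr{C}]\in K_0(T). \]
This is the class of the cotangent complex. It is independent of $P$ and compatible with base change, and $\tau(T'/S)=\tau(T'/T)+\tau(T/S)|_{T'}$ for $T'\to T$ syntomic \cite[Exp.~VIII, \S\S 1--2]{SGA6}.

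A finite syntomic cover $Y\to S$ with $\tau(Y/S)=0$ is framed. Indeed, embed $Y$ in $\AA^c_S$. Then $[\mathscr{C}]=[\Oo_Y^c]$, and since $Y$ is affine, $\mathscr{C}\oplus\Oo_Y^k\simeq\Oo_Y^{c+k}$ for some $k$. The left side is the conormal sheaf of $Y\subseteq\AA^c_S\times\{0\}\subseteq\AA^{c+k}_S$.

\subsection{}
\label{thickening}
Let $M$ be a line bundle on an affine scheme $T$, and let $m\geq 1$. Let
\[ T(M,m)=\Spec\big(\Oo_T\oplus M\oplus\cdots\oplus M^{m-1}\big) \]
be the closed subscheme of $\Spec\Sym M$ defined by the ideal generated by $M^m$. Locally it is given by an equation $x^m=0$, so it is a finite syntomic cover of $T$, and
\begin{equation}\label{tauthick}
\tau(T(M,m)/T)=[M]-[M^m].
\end{equation}
Changing a conormal bundle by such thickenings is an idea of Ferrand \cite{Ferrand}.

\begin{lemma}[Gabber--Liu--Lorenzini]\label{cutting}
Let $P\to S$ be smooth and projective, with all fibers nonempty of pure dimension $r$, and let $\Oo(1)$ be relatively very ample. There are integers $d_1,\ldots,d_r\geq 1$ and sections $s_i$ of $\Oo(d_i)$ whose common zero scheme $T$ is a finite syntomic cover of $S$, with conormal sheaf $\bigoplus_i\Oo(-d_i)|_T$ in $P$.
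\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 5.1]{GLL}. If $Z$ is projective and finitely presented over an affine scheme, and $\Oo(1)$ is relatively very ample, then for large $d$ there is a section $s$ of $\Oo(d)$ whose zero locus contains no positive-dimensional irreducible component of any fiber.

Suppose that $Z\to S$ is syntomic with nonempty fibers of pure dimension $e\geq 1$. The fibers are Cohen--Macaulay, so $s$ is a nonzerodivisor on each of them, and its zero scheme is a relative effective Cartier divisor. This divisor is syntomic over $S$. Its fibers have pure dimension $e-1$, and they are nonempty by ampleness. Starting from $Z=P$ and repeating $r$ times, we obtain $T$.
\end{proof}

\subsection{}
Let $\Fl$ be the scheme of complete flags in $\ZZ^N$, and let $L_1,\ldots,L_N$ be the graded pieces of the universal flag. For $\lambda\in\ZZ^N$ put $L_\lambda=\bigotimes_i L_i^{\lambda_i}$. Let $\Lambda\subseteq K_0(\Fl)$ be the subgroup generated by the classes $[L_\lambda]$, and let $\Lambda_0\subseteq\Lambda$ be the subgroup of elements of rank zero.

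Covers only allow us to \emph{add} classes of the form \eqref{tauthick}. The next lemma shows that on $\Fl$ no subtraction is needed.

\begin{lemma}\label{monoid}
Every element of $\Lambda_0$ is a finite sum of elements of the form $[L_\lambda]-[L_\lambda^m]$, with $\lambda\in\ZZ^N$ and $m\geq 1$.
\end{lemma}

\begin{proof}
The $j$-th elementary symmetric function of $[L_1],\ldots,[L_N]$ is $[\bigwedge^j\Oo^N]=\binom{N}{j}$. Hence any symmetric Laurent polynomial with integer coefficients takes the same value at $([L_1],\ldots,[L_N])$ as at $(1,\ldots,1)$. With $n=N!$ and $w$ running through the symmetric group, we get for every $\lambda$
\begin{equation}\label{symmetric}
\sum_w[L_{w\lambda}]=n,\qquad \prod_w\big(U-[L_{w\lambda}]\big)=(U-1)^n\quad\text{in }K_0(\Fl)[U].
\end{equation}

Let $\Gamma$ be the set of finite sums as in the statement, including the empty sum. The first identity, applied to $\lambda$ and $m\lambda$, gives
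\[ -\big([L_\lambda]-[L_\lambda^m]\big)=\sum_{w\neq 1}\big([L_{w\lambda}]-[L_{w\lambda}^m]\big). \]
Thus $\Gamma$ is a group. Let $x=[L_\lambda]$. Setting $U=x$ in the second identity gives $(x-1)^n=0$. We rewrite this as $1=\sum_{j=1}^n c_jx^j$, where $c_j=(-1)^{j+1}\binom{n}{j}$. As $\sum_j c_j=1$, we find
\[ x-1=\sum_{j=1}^n c_j(x-x^j)\in\Gamma. \]
The elements $[L_\lambda]-1$ generate $\Lambda_0$, so $\Gamma=\Lambda_0$.
\end{proof}

\begin{proposition}\label{framing}
For every finite syntomic cover $Y\to S$, there is a finite syntomic cover $Y'\to Y$ such that $Y'\to S$ is framed.
\end{proposition}

\begin{proof}
Embed $Y$ in $\AA^c_S$. The conormal sheaf $E$ is locally free of rank $c$. Since $Y$ is affine, $E$ is a direct summand of $\Oo_Y^N$ for some $N$. This defines a map from $Y$ to the Grassmannian $\Gr$ of rank $c$ subbundles of $\ZZ^N$. Let $\Fl\to\Gr$ send a flag to its $c$-th step, put $P=\Fl\times_{\Gr}Y$, and let $\phi\colon P\to\Fl$ be the projection.

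Then $P$ is a closed subscheme of $\Fl\times Y$, and it is smooth over $Y$ with nonempty fibers of some pure dimension $r$. Choose $\mu$ with $L_\mu$ very ample. Let $T\subseteq P$ be the finite syntomic cover of $Y$ given by Lemma~\ref{cutting} for $\Oo(1)=\phi^*L_\mu$. On $P$ we have $[E]=\phi^*([L_1]+\cdots+[L_c])$ and $\Omega^1_{P/Y}=\phi^*\Omega^1_{\Fl/\Gr}$. Therefore $\tau(T/S)$ is the pullback to $T$ of
\[ \xi=c-\sum_{i=1}^c[L_i]+[\Omega^1_{\Fl/\Gr}]-\sum_{i=1}^r[L_\mu^{-d_i}]. \]
The bundle $\Omega^1_{\Fl/\Gr}$ has rank $r$ and is an iterated extension of line bundles $L_i\otimes L_j^{-1}$. Hence $\xi\in\Lambda_0$.

By Lemma~\ref{monoid} we can write $-\xi=\sum_j\big([L_{\lambda_j}]-[L_{\lambda_j}^{m_j}]\big)$. Let $M_j$ be the pullback of $L_{\lambda_j}$ to $T$, and let $Y'$ be the fiber product over $T$ of the covers $T(M_j,m_j)$. By \eqref{tauthick} and additivity, $\tau(Y'/S)=0$. So $Y'\to S$ is framed by \ref{tau}.
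\end{proof}

\section{Noether normalization along a finite subscheme}
\label{s:noether}

A finitely presented algebra over a general ring need not admit a Noether normalization. We show that it does after localization around a finite subscheme, the number of variables being the number of equations of that subscheme (Proposition~\ref{noether}). We then perturb the normalization to make it \'etale (Proposition~\ref{key}).

\subsection{Normalization}
We begin with one equation. The cohomological argument is the one used by Zariski and Fujita to remove base loci \cite{Zariski,Fujita}.

\begin{lemma}\label{oneequation}
Let $A$ be a ring, $B$ a finitely presented $A$-algebra, and $g\in B$ an element such that $B/gB$ is finite over $A$. There exist $m\geq 1$ and $t\in 1+gB$ such that the map
\[ A[U]\longrightarrow B[1/t],\qquad U\mapsto g^m/t, \]
is finite.
\end{lemma}

\begin{proof}
The algebra $B$ and the element $g$ are defined over a finitely generated subring of $A$. After enlarging that subring, so are monic equations modulo $g$ for a finite set of generators of $B$. The conclusion is stable under base change, so we may assume that $A$ is noetherian.

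Let $S=\Spec A$, $C=\Spec B$ and $Y=V(g)$. Choose an open immersion of $C$ into a projective $S$-scheme $\overline C$, and let $\Jj$ be the ideal sheaf of $\overline C\setminus C$ with its reduced structure. Being finite over $S$, the subscheme $Y$ is closed in $\overline C$. Thus $C$ and $\overline C\setminus Y$ form an open covering of $\overline C$, and $g$ is a unit on their intersection. Gluing trivial bundles along $g$, we obtain a line bundle $\Ll$ on $\overline C$ with a trivialization over $C$, and a section $s$ of $\Ll$ which equals $g$ on $C$ and vanishes nowhere on $\overline C\setminus Y$.

Put $\Ff_m=\Jj\otimes\Ll^m$. The map $s\colon\Ff_{m-1}\to\Ff_m$ is an isomorphism outside $Y$, and its cokernel is $\Oo_Y$. Its kernel and cokernel have support finite over $S$, so they have no higher cohomology. We therefore get exact sequences
\[ H^0(\overline C,\Ff_m)\longrightarrow B/gB\longrightarrow H^1(\overline C,\Ff_{m-1})\longrightarrow H^1(\overline C,\Ff_m)\longrightarrow 0. \]
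The kernels of the surjections $H^1(\overline C,\Ff_0)\to H^1(\overline C,\Ff_m)$ form an increasing chain in a finitely generated $A$-module, so they stabilize. For large $m$, the map $H^1(\overline C,\Ff_{m-1})\to H^1(\overline C,\Ff_m)$ is thus bijective. Hence $1\in B/gB$ lifts to a section $\tilde t$ of $\Ff_m\subseteq\Ll^m$. Let $t\in 1+gB$ be its restriction to $C$.

The sections $s^m$ and $\tilde t$ of $\Ll^m$ have no common zero, so they define a proper morphism $(s^m:\tilde t)\colon\overline C\to\PP^1_S$. The preimage of $\AA^1_S$ is the locus where $\tilde t\neq 0$. Since $\tilde t$ vanishes on $\overline C\setminus C$, this locus is $\Spec B[1/t]$. Hence $g^m/t\colon\Spec B[1/t]\to\AA^1_S$ is proper and affine, and so finite.
\end{proof}

\begin{proposition}\label{noether}
Let $A$ be a ring, $B$ a finitely presented $A$-algebra, and $I=(g_1,\ldots,g_c)$ an ideal of $B$ such that $B/I$ is finite over $A$. There exist $t\in 1+I$ and $f_1,\ldots,f_c\in B[1/t]$ such that $B[1/t]$ is finite over $A[f_1,\ldots,f_c]$.
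\end{proposition}

\begin{proof}
We use induction on $c$, for all base rings at once. The case $c=0$ is trivial.

Let $c\geq 1$ and $J=(g_1,\ldots,g_{c-1})$. Apply Lemma~\ref{oneequation} to $B/J$ and $g_c$, and lift the resulting element to $t_1\in 1+g_cB$. Put $B_1=B[1/t_1]$ and $f_c=g_c^m/t_1$. Regard $B_1$ as an algebra over the polynomial ring $A_1=A[U]$ through $U\mapsto f_c$. It is finitely presented, and $B_1/JB_1$ is finite over $A_1$.

By induction there are $t_2\in 1+JB_1$ and $f_1,\ldots,f_{c-1}\in B_1[1/t_2]$ such that $B_1[1/t_2]$ is finite over $A[f_1,\ldots,f_c]$. Write $t_2=b/t_1^k$ with $b\in t_1^k+J$. Then $t=t_1b$ lies in $1+I$, and $B_1[1/t_2]=B[1/t]$.
\end{proof}

\subsection{Perturbation by $p$-th powers}
The next lemma says that finiteness survives a perturbation of lower order.

\begin{lemma}\label{perturb}
Let $R\to B$ be a ring map, and let $f_1,\ldots,f_c,\sigma_1,\ldots,\sigma_c\in B$. Suppose that each $\sigma_i$ is integral over $R[f_1,\ldots,f_c]$. Then for all large integers $q$, the $f_i$ are integral over $R[h_1,\ldots,h_c]$, where $h_i=f_i^q-\sigma_i$.
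\end{lemma}

\begin{proof}
Choose equations
\[ \sigma_i^{d_i}+\sum_{j=1}^{d_i}a_{ij}(f_1,\ldots,f_c)\,\sigma_i^{d_i-j}=0, \]
where the $a_{ij}$ are polynomials over $R$. Let $q$ exceed the total degrees of all the $a_{ij}$. Substituting $\sigma_i=f_i^q-h_i$, we express $f_i^{qd_i}$ as an $R[h]$-linear combination of monomials in $f_1,\ldots,f_c$ of total degree less than $qd_i$. By induction on the total degree, $R[h][f]$ is spanned over $R[h]$ by the finitely many monomials $f_1^{e_1}\cdots f_c^{e_c}$ with $e_i<qd_i$ for all $i$.
\end{proof}

\begin{proposition}\label{key}
Let $A$ satisfy $(*)$ and put $S=\Spec A$. Let $B$ be an \'etale algebra over a polynomial ring in $c$ variables over $A$, and let $I=(g_1,\ldots,g_c)\subseteq B$ be an ideal such that $\Spec B/I\to S$ is finite and surjective. There exist $t\in 1+I$ and a finite surjective $S$-morphism
\[ h\colon\Spec B[1/t]\longrightarrow\AA^c_S \]
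which is \'etale at all points lying over the zero section. In particular, $h^{-1}(0)\to S$ is a finite \'etale cover. If $A$ is an $\FF_p$-algebra, $h$ can be chosen \'etale everywhere.
\end{proposition}

\begin{proof}
By Proposition~\ref{noether}, after replacing $B$ by $B[1/t]$ we may assume that $B$ is finite over $A[f_1,\ldots,f_c]$. This replacement does not change $B/I$. By \ref{stable}, we can write $A=A_0[1/\pi]$, where $\pi\in\{1,p\}$ and $A_0\subseteq A$ is a subring whose Jacobson radical contains $p$. Every element of $B$ becomes integral over $A_0[f]$ after multiplication by a power of $\pi$.

Let $\sigma_1,\ldots,\sigma_c\in B$ be the images of the variables. As $\pi$ is a unit in $A$, we may multiply the $\sigma_i$ by a power of $\pi$, and so assume that they are integral over $A_0[f]$. The $d\sigma_j$ form a basis of $\Omega^1_{B/A}$. Write $df_i=\sum_j u_{ij}\,d\sigma_j$, and choose $k\geq 0$ such that all $\pi^ku_{ij}$ are integral over $A_0[f]$. Now let $q=p^a$, where $a>k$ and $q$ is large enough for Lemma~\ref{perturb} to apply with $R=A_0$. Put
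\[ h_i=f_i^q-\sigma_i,\qquad h=(h_1,\ldots,h_c). \]

The $f_i$ are integral over $A_0[h]$, and $B$ is finite over $A[f]$. Hence $h$ is finite. For $s\in S$, the fiber $\Spec B\otimes_A k(s)$ is nonempty, because $\Spec B/I\to S$ is surjective. It is \'etale over $\AA^c_{k(s)}$, so it has dimension $c$. A finite map from it to $\AA^c_{k(s)}$ is therefore surjective, and so $h$ is surjective.

It remains to examine the differentials
\begin{equation}\label{jacobian}
dh_i=-\sum_j\big(\delta_{ij}-qf_i^{q-1}u_{ij}\big)\,d\sigma_j.
\end{equation}
If $p=0$ in $A$, then $dh_i=-d\sigma_i$ and $h$ is \'etale. In general, let $D=B/(h_1,\ldots,h_c)$, and let $D_0\subseteq D$ be the subring of elements integral over $A_0$. The images of the $f_i$ lie in $D_0$, since the $f_i$ are integral over $A_0[h]$. Hence so do the images of the $\pi^ku_{ij}$. As $q/(p\pi^k)$ is an integer, the image of
\[ qf_i^{q-1}u_{ij}=p\cdot\frac{q}{p\pi^k}\cdot f_i^{q-1}\cdot\pi^ku_{ij} \]
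lies in $pD_0$. The determinant of the matrix $(\delta_{ij}-qf_i^{q-1}u_{ij})$ thus maps into $1+pD_0$. This set consists of units, since $p$ lies in the Jacobson radical of $D_0$ by \ref{stable}. By \eqref{jacobian} and the Jacobian criterion, $h$ is \'etale at every point of $\Spec D=h^{-1}(0)$.
\end{proof}

\section{Existence of finite \'etale quasi-sections}
\label{s:main}

\begin{theorem}\label{main}
Let $A$ be a ring satisfying $(*)$, and put $S=\Spec A$.
\begin{enumerate}[(a)]
\item A henselian property of $A$-algebras which holds for some finite syntomic cover of $A$ holds for some finite \'etale cover of $A$.
\item Let $X$ be a smooth $S$-scheme, a smooth quasi-separated algebraic space over $S$, or a smooth algebraic stack over $S$ with quasi-affine diagonal. Then $X\to S$ has a finite \'etale quasi-section if and only if it has a finite syntomic quasi-section.
\end{enumerate}
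\end{theorem}

\noindent\emph{Proof.}

\subsubsection{}
Part (b) is part (a) for the property \ref{ex:henselian}(a), so we prove (a). Let $\Pp$ be henselian, and let $B$ be a finite syntomic cover of $A$ having $\Pp$. By Proposition~\ref{framing} and \ref{def:henselian}(i), we may assume that $B$ is framed. Thus $B=Q/I$, where $Q=A[x_1,\ldots,x_c]$, the ideal $I$ is finitely generated, and $I/I^2$ is a free $B$-module of rank $c$. Choose $g_1,\ldots,g_c\in I$ lifting a basis.

\subsubsection{}
By Lemma~\ref{neighborhood}, there is an \'etale $Q$-algebra $Q'$ with $Q'/IQ'=B$ which has $\Pp$. We have $IQ'=(g_1,\ldots,g_c)Q'+(IQ')^2$. By Nakayama's lemma, some $e\in 1+IQ'$ annihilates $IQ'/(g_1,\ldots,g_c)Q'$. The algebra $Q''=Q'[1/e]$ is \'etale over $Q$, it has $\Pp$, and $Q''/(g_1,\ldots,g_c)=B$.

\subsubsection{}
Since $\Spec B\to S$ is finite and surjective, Proposition~\ref{key} applies to $Q''$ and the $g_i$. It provides a finite \'etale cover $A'=Q''[1/t]/(h_1,\ldots,h_c)$ of $A$. As $A'$ receives an $A$-algebra map from $Q''$, it has $\Pp$. \hfill$\qed$

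\begin{theorem}\label{projective}
Let $A$ satisfy $(*)$. Every smooth projective surjective morphism $X\to S=\Spec A$ has a finite \'etale quasi-section.
\end{theorem}

\begin{proof}
Write $X$ as a finite disjoint union of open and closed subschemes $X_r$ of pure relative dimension $r$. The image $S_r$ of $X_r$ is open and closed in $S$, and the $S_r$ cover $S$. Lemma~\ref{cutting} gives a finite syntomic quasi-section $T_r$ of $X_r\to S_r$. Then $\coprod_r T_r$ is a finite syntomic quasi-section of $X\to S$, and Theorem~\ref{main}(b) applies.
\end{proof}

\subsection{Remark}
\label{dedekind}
Suppose that $S$ is an excellent Dedekind scheme and that $T\to X$ is any finite quasi-section. The normalization of a component of $T$ dominating $S$ is regular and flat over $S$, hence is a finite syntomic cover. So for such $S$, the word ``syntomic'' can be omitted from Theorem~\ref{main}(b). Together with the theorem of Rumely and Moret-Bailly, this recovers the result of Tamagawa quoted in \ref{intro:tamagawa}, for $X$ separated and of finite type.

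Tamagawa also imposes local conditions at the points at infinity of $S$. We prove no analogue of this refinement. We also do not know whether ``syntomic'' can be omitted when $S$ is normal of higher dimension.

\section{Counterexamples}
\label{s:examples}

The following examples show that the hypotheses in Section~\ref{s:main} are needed. They also show that the quasi-sections we construct cannot in general be closed subschemes of $X$, in contrast with those of \cite{GLL}.

\subsection{The base must be affine}
\label{ex:affine}
Let $k$ be an algebraically closed field. Let $F\subseteq\PP^2\times(\PP^2)^\vee$ be the variety of incident pairs of a point and a line. The projection $F\to\PP^2$ is the bundle of lines in the tangent bundle $T_{\PP^2}$. A section would give a nowhere vanishing section of $T_{\PP^2}(a)$ for some $a\in\ZZ$. This is impossible, because $c_2(T_{\PP^2}(a))$ has degree $a^2+3a+3\neq 0$. As $\PP^2$ is simply connected, $F\to\PP^2$ has no finite \'etale quasi-section, in any characteristic.

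\subsection{Characteristic zero}
\label{ex:charzero}
Let $S$ be the complement of $F$ in $\PP^2\times(\PP^2)^\vee$, and put $X=F\times_{\PP^2}S$. The variety $S$ is affine, and $S\to\PP^2$ is a Zariski locally trivial bundle with fiber $\AA^2$. The maps $S\to\PP^2$ and $X\to F$ therefore induce isomorphisms of Chow rings. So the argument of \ref{ex:affine} shows that $X\to S$ has no section, and that the pullback of $T_{\PP^2}$ to $S$ does not split. If $k=\CC$, then $S$ is simply connected, and (A), (B) and (C) all fail.

\begin{proposition}
In the situation of \ref{ex:charzero}, suppose that $k$ has odd characteristic. Then $X\to S$ has a finite \'etale quasi-section, but no nonempty closed subscheme of $X$ is finite \'etale over $S$.
\end{proposition}

\begin{proof}
The first assertion is Theorem~\ref{projective}. Suppose that $D\subseteq X$ is finite \'etale over $S$, of degree $m\geq 1$. Then $D$ is a smooth divisor. Let $x$ and $y$ be the hyperplane classes of $\PP^2$ and $(\PP^2)^\vee$. The group $\CH^1(X)$ has basis $x,y$, the group $\CH^2(X)$ has basis $x^2,y^2$, and $xy=x^2+y^2$. The relative canonical class is $K=x-2y$, and $[D]=ax+my$ for some $a\in\ZZ$.

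Since $D\to S$ is \'etale, adjunction gives $(K+[D])\cdot[D]=0$. The coefficients of $x^2$ and $y^2$ give
\[ a(a+1)=m(m-2)=-(2am+m-2a). \]
The second equality says that $(m-1)(m+2a)=0$. If $m=1$, the first gives $a^2+a+1=0$, which is impossible. If $m=-2a$, the first gives $3a(a+1)=0$, so $m=2$.

Now all units on $S$ are constant and $\Pic(S)=\ZZ$. By Kummer theory, every \'etale double cover of $S$ is trivial. So $D$ contains a section of $X\to S$, contradicting \ref{ex:charzero}.
\end{proof}

\subsection{A finite quasi-section is not enough}
Let $k$ be a field of characteristic $p$ which is not algebraic over $\FF_p$. Let $S$ be the nodal curve obtained from $\AA^1_k$ by identifying $0$ and $1$. Then $\Pic(S)=k^\times$ contains a class $L$ of infinite order. The associated $\mathbb{G}_m$-torsor $X\to S$ is smooth, and it has a section over the normalization of $S$. If it had a section over a cover of degree $d$, then taking norms would show that $L^d$ is trivial. So $X\to S$ has a finite quasi-section but no finite \'etale one.

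\section{Bundles, torsors and cohomology classes}
\label{s:applications}

Throughout this section, $A$ satisfies $(*)$ and $S=\Spec A$. By \ref{stable}, the results of Section~\ref{s:main} remain available after replacing $S$ by a finite \'etale cover.

\begin{corollary}[\'Etale splitting principle]\label{splitting}
Let $E$ be a vector bundle of rank $r$ on $S$, and let $n\geq 1$ be any integer, possibly divisible by $p$. There is a finite \'etale cover $S'\to S$ and there are line bundles $M_1,\ldots,M_r$ on $S'$ such that
\[ E|_{S'}\simeq M_1^n\oplus\cdots\oplus M_r^n. \]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{projective} to the bundle of complete flags in $E$. On the resulting cover, $E$ has a filtration whose graded pieces are line bundles, and this filtration splits because the cover is affine.

It remains to show that a line bundle $L$ on $S$ becomes an $n$-th power on a finite \'etale cover. Since $L$ is generated by finitely many sections, it is the pullback of $\Oo(1)$ under a map $S\to\PP^N_\ZZ$. The endomorphism of $\PP^N_\ZZ$ raising the coordinates to the $n$-th power is a finite syntomic cover which pulls $\Oo(1)$ back to $\Oo(n)$. By base change, $L$ is an $n$-th power on a finite syntomic cover of $S$. We conclude by Theorem~\ref{main}(a) and \ref{ex:henselian}(b).
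\end{proof}

\begin{corollary}
Every reductive group scheme $G$ over $S$ acquires, on a finite \'etale cover of $S$, a Borel subgroup containing a maximal torus.
\end{corollary}

\begin{proof}
The scheme of Borel subgroups of $G$ is smooth, projective and surjective over $S$ \cite[Exp.~XXII, 5.8.3]{SGA3}, so Theorem~\ref{projective} applies to it. Over an affine base, a Borel subgroup has a Levi subgroup \cite[Exp.~XXVI, 2.3]{SGA3}, and this is a maximal torus of $G$.
\end{proof}

\begin{corollary}\label{torsors}
Let $G$ be a smooth quasi-separated group scheme over $S$. Let $X$ be a $G$-torsor which is induced, along a homomorphism $H\to G$, from an fppf torsor under a finite locally free group scheme $H$. Then $X$ is trivial on a finite \'etale cover of $S$. This applies in particular to line bundles of finite order, and to torsors of finite order under abelian schemes, even if the order is divisible by $p$.
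\end{corollary}

\begin{proof}
The torsor $X$ is a smooth quasi-separated algebraic space. A finite group scheme over a field is a local complete intersection, so an $H$-torsor is a finite syntomic cover of $S$. The given $H$-torsor maps to $X$, and Theorem~\ref{main}(b) applies. If $G$ is $\mathbb{G}_m$ or an abelian scheme, then multiplication by $n$ on $G$ is finite and faithfully flat. Hence a class in $H^1(S,G)$ killed by $n$ comes from $H^1_{\rm fppf}(S,G[n])$.
\end{proof}

Finally, we recover the theorem recalled in \ref{intro:kpi1}. In mixed characteristic, the noetherian and henselian hypotheses of \cite{AchingerWild} are replaced by $(*)$.

\begin{corollary}\label{kpi1}
Let $\Ff$ be a locally constant constructible abelian sheaf on $S$, and let $\zeta\in H^i(S,\Ff)$ with $i>0$. Then $\zeta$ vanishes on a finite \'etale cover of $S$. In particular, if $S$ is connected, it is a $K(\pi,1)$.
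\end{corollary}

\begin{proof}
After passing to a finite \'etale cover, and then to open and closed pieces, we may assume that $\Ff$ is constant. By repeatedly adjoining roots of all monic polynomials, we obtain an $A$-algebra $\overline A$ in which every monic polynomial splits. It is a filtered colimit of algebras built from $A$ by finitely many steps of the form $B\mapsto B[x]/(\text{monic polynomial of positive degree})$. Each of these is a finite syntomic cover of $A$.

For a ring in which every monic polynomial splits, the \'etale cohomology with finite constant coefficients vanishes in positive degrees \cite[\'Etale Cohomology, section ``Absolutely integrally closed vanishing'']{Stacks}. So $\zeta$ vanishes over $\overline A$, and hence on a finite syntomic cover of $S$. By Theorem~\ref{main}(a) and \ref{ex:henselian}(c), it vanishes on a finite \'etale cover. The last assertion is the characterization of $K(\pi,1)$ schemes in \cite[\S 3]{Achinger}.
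\end{proof}

\end{document}
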